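# Bounded negativity is not uniform: arbitrarily negative curves on eleven-point blow-ups of the complex plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth irreducible curves of arbitrarily negative self-intersection on blow-ups of the complex projective plane at eleven distinct points. The points vary with the curve. It follows that the Harbourne constant of every smooth complex projective surface is $-\infty$. It also follows that negativity is unbounded in a single smooth family of canonically polarized surfaces. For blow-ups at $n$ points with rational coordinates, we show that negativity can grow exponentially in $n$.

## 1. Introduction

Surfaces are smooth, projective and complex unless stated otherwise. The Bounded Negativity Conjecture (BNC) predicts that for every surface $X$ there is a number $b(X)$ such that $C^2\ge -b(X)$ for all irreducible curves $C\subset X$. It is open. It fails in positive characteristic, even for rational surfaces [CvD].

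### Previous results

The known general bounds depend on the curve. Using Miyaoka's inequality [Mi], Ciliberto and Roulleau [CR, Theorem 1.1] bound the canonical degree of a negative curve of geometric genus $g\geq 1$ on a surface of non-negative Kodaira dimension. By adjunction, their result gives
$$-C^2\le g-1+\tfrac34a+\tfrac14\sqrt{9a^2+24a(g-1)},\qquad a=3c_2(X)-K_X^2 .$$
Curves of bounded genus have bounded negativity on every surface [BHK, Ha]. On a blow-up of $\mathbb P^2$ at $n$ distinct points, the strict transform of an irreducible curve of degree $d$ has $C^2\ge -nd$ [LP]. The natural route to BNC is to remove the dependence on $g$ or $d$ from such bounds.

The Harbourne constants of [BDH] make this route precise. Let $H(S;n)$ be the infimum of $C^2/n$, where $C$ runs over the strict transforms of reduced curves on all blow-ups of $S$ at $n$ distinct points. Put $H(S)=\inf_nH(S;n)$. If $H(S;n)$ is finite, then BNC holds on all these blow-ups.

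The authors of [BDH] proved $C^2>-4n$ for line arrangements. They asked whether $H(\mathbb P^2)\ge-4$ (Problem 3.10), and whether $H(S)=-\infty$ ever happens (Example 2.2). Roulleau [Ro] showed that $H(\mathbb P^2)\le-4$. Pokora and Roé [PR] found reducible curves with $n$ ordinary singularities and $C^2/n$ tending to $-25/7$. To our knowledge, no reduced complex plane curve with $C^2\le-4n$ was known, and no irreducible one with $C^2\le-2n$; see [BDH, Remark 2.4] and [DHS, §1].

### New results

We show that no bound in terms of $n$ exists, linear or otherwise.

**Theorem A.** *Let $N=2k+1\ge13$ be a prime with $N\equiv1\pmod 3$. There are eleven distinct points of $\mathbb P^2$ whose blow-up $X_N$ contains a smooth irreducible curve $C_N$ of genus $k(k-1)$ with*
$$C_N^2=-(N+1).$$
*In particular, $H(\mathbb P^2;n)=-\infty$ for every $n\ge11$.*

The number eleven is at most one more than the minimum possible. On a blow-up at $n\le9$ distinct points, $-K$ is effective. An irreducible curve not contained in a given anticanonical divisor has $C^2\ge-2$. The components of that divisor are exceptional curves or have degree at most $3$, so they have $C^2\ge-8$.

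**Corollary B.**

1. *For every surface $S$ there is an $n$ such that the blow-ups of $S$ at $n$ distinct points contain smooth irreducible curves of arbitrarily negative self-intersection. Hence $H(S)=-\infty$.*
2. *For $N$ as in Theorem A, there is an irreducible plane curve with exactly $33$ singular points, all ordinary, whose degree and multiplicities satisfy $d^2-\sum m_i^2=-(N+1)$.*
3. *There is a smooth projective family of surfaces with ample canonical class, over a smooth irreducible variety, whose fibres contain smooth irreducible curves of arbitrarily negative self-intersection.*

By (3), $b(X)$ cannot be bounded in terms of the Chern numbers or even the deformation type of $X$. In particular, the genus cannot be eliminated from the inequality of Ciliberto and Roulleau.

The same mechanism gives a result over $\mathbb Q$. Let $F_1=F_2=1$, $F_3=2,\dots$ be the Fibonacci numbers.

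**Theorem C.** *Let $m\ge4$ be prime to $3$. There is a set of at most $12m$ distinct points of $\mathbb P^2(\mathbb Q)$ whose blow-up contains a smooth geometrically irreducible curve $C$, defined over $\mathbb Q$, with $C^2=-F_m$.*

These results do **not** disprove BNC for an individual surface, because $X_N$ varies with $N$.

### Method

Pulling back by a cover of degree $N$ multiplies self-intersections by $N$. This idea has been used before in the subject [BHK, Ro, PR], but such covers usually make the Picard number grow with $N$. We use a cover that creates multiple elliptic fibres, which does not change the Picard number. A quotient by an automorphism of order three then makes the surface rational. The result is a two-point blow-up of a Halphen surface of index $N$ (see [CD] for these surfaces).

## 2. A covering lemma

**Lemma 2.1.** *Let $\psi:Y\to S$ be a morphism of surfaces of degree $N\ge2$, and let $\Gamma\subset S$ be a smooth irreducible curve. Assume the following.*

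- *Over a neighbourhood of $\Gamma$, the map $\psi$ is finite, and is étale outside a smooth, possibly disconnected, curve $\Delta$.*
- *Over each point of $\Delta$, it has the local analytic form $(\eta,\xi)\mapsto(\eta^N,\xi)$.*
- *The set $\Gamma\cap\Delta$ consists of $s$ points of intersection multiplicity $N$ and $r\ge1$ transversal points.*

*Then $\psi^*\Gamma$ is reduced and irreducible, and its singularities are $s$ ordinary $N$-fold points. Its strict transform $\widetilde C$ on the blow-up of these points is smooth, and*
$$\widetilde C^{\,2}=N(\Gamma^2-sN),\qquad 2g(\widetilde C)-2=N\bigl(2g(\Gamma)-2\bigr)+r(N-1).$$

*Proof.* Away from $\Delta$ the pull-back is smooth. Near a point of $\Gamma\cap\Delta$, use coordinates $(z,\xi)$ on $S$ with $z=\eta^N$.

At a transversal point, $\Gamma$ has an equation $\xi=\phi(z)$. Its pull-back $\xi=\phi(\eta^N)$ is smooth and totally ramified over $\Gamma$.

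At a point of multiplicity $N$, the curve $\Gamma$ has an equation $z=c(\xi)\xi^N$ with $c(0)\ne0$. Its pull-back $\eta^N=c(\xi)\xi^N$ has an ordinary $N$-fold point, and each branch is unramified over $\Gamma$.

Every component of $\psi^*\Gamma$ maps onto $\Gamma$, so it contains the unique point above a transversal point. The divisor is smooth there, so there is only one component. The formulas follow from $(\psi^*\Gamma)^2=N\Gamma^2$ and Riemann–Hurwitz. ∎

## 3. The construction

Fix $N=2k+1$ as in Theorem A, and let $\omega=e^{2\pi i/3}$. Let $E$ be the elliptic curve
$$v^3=u(u-1)$$
with origin $(0,0)$ and automorphism $\sigma(u,v)=(u,\omega v)$. Then $E\cong\mathbb C/\mathbb Z[\omega]$, and $\sigma$ is multiplication by $\omega$. Its fixed points $o_1,o_2,o_3$ lie over $u=0,1,\infty$.

### 3.1. A highly ramified function

**Lemma 3.1.** *There is a morphism $f:E\to\mathbb P^1$ of degree $3k$ such that:*

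- *$f\circ\sigma=\omega f$, and $f(o_i)=0$ for $i=1,2,3$;*
- *over each cube root of unity, the fibre of $f$ consists of one point of multiplicity $N$ and $k-1$ simple points.*

*Proof.* Consider the following connected bipartite plane graph. Place vertices
$$b_1,\ w_1,\ b_2,\ w_2,\ \dots,\ w_{k-1},\ b_k$$
in a row, with the $b_i$ black and the $w_i$ white. Join $b_i$ to $w_i$ by one edge, and $w_i$ to $b_{i+1}$ by two edges. In the outer face, attach two white leaves to $b_1$ and one white leaf to $b_k$.

The graph has $3k$ edges, and every vertex other than the three leaves has valency $3$. There are $k-1$ faces with two sides. The outer face has $6k-2(k-1)=2N$ sides.

By Riemann's existence theorem in the form of dessins d'enfants [LZ, Chapters 1–2], there is a rational function $\beta(u)$ of degree $3k$ whose fibres have the following multiplicities:
$$\beta^{-1}(0):(3^{k-1},1^3),\qquad \beta^{-1}(\infty):(3^k),\qquad \beta^{-1}(1):(N,1^{k-1}).$$
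Choose the coordinate $u$ so that the three simple zeros are $0,1,\infty$. The divisor of $\beta/(u(u-1))$ is then divisible by $3$. Hence $\beta=u(u-1)R(u)^3$ for some rational function $R$.

Put $f=vR(u)$. Then $f\circ\sigma=\omega f$ and $f^3=\beta(u)$. So $\deg f=3k$ and $f(o_i)=0$.

The map $u:E\to\mathbb P^1$ is unramified over $\beta^{-1}(1)$. Each point of $\beta^{-1}(1)$ has three preimages, on which $f$ takes the values $1,\omega,\omega^2$. At these preimages $f$ has the same ramification index as $\beta$. ∎

Let $\sigma$ act on $\mathbb P^1\times E$ by $(z,x)\mapsto(\omega z,\sigma x)$. The graph
$$\Gamma=\{(f(x),x):x\in E\}$$
is $\sigma$-invariant. Its normal bundle is $f^*T_{\mathbb P^1}$, so
$$\Gamma^2=6k=3N-3. \tag{1}$$

### 3.2. A cover with multiple elliptic fibres

Since $N\equiv1\pmod3$, there is $\pi\in\mathbb Z[\omega]$ of norm $N$. Multiplication by $\pi$ is an isogeny $E\to E$ commuting with $\sigma$. Its kernel $A$ is cyclic of order $N$. Regard $A$ as a group of translations, and put
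$$G=A\rtimes\langle\sigma\rangle\subset\operatorname{Aut}(E).$$

Let $\tau$ generate $A$. The elements $\sigma,\tau,(\sigma\tau)^{-1}$ generate $G$, have product $1$, and have orders $3,N,3$. Riemann's existence theorem gives a connected Galois cover $t:B\to\mathbb P^1$ with group $G$, branched exactly over $0,1,\infty$, with these local monodromies.

The cyclic triple cover $B/A\to\mathbb P^1$ is branched only over $0$ and $\infty$. So $B/A\cong\mathbb P^1$ has a coordinate $z$ with $t=z^3$. After replacing $z,t$ by their inverses if necessary, we have $z\circ\sigma=\omega z$. The map $z:B\to\mathbb P^1$ has degree $N$. It is totally ramified over the three cube roots of unity and unramified elsewhere.

Let $G$ act diagonally on $B\times E$. The subgroup $A$ acts freely, so
$$Y=(B\times E)/A$$
is a smooth projective surface with an action of $\sigma$. There is a finite $\sigma$-equivariant morphism of degree $N$,
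$$\psi:Y\to\mathbb P^1\times E,\qquad [b,x]\mapsto(z(b),\pi x).$$

Both $B\times E\to Y$ and $\pi$ are étale. Hence $\psi$ is étale outside $\Delta=\{z^3=1\}\times E$, and has the local form $(\eta,\xi)\mapsto(\eta^N,\xi)$ over $\Delta$. The fibres of $z:Y\to\mathbb P^1$ over the cube roots of unity are smooth elliptic curves with multiplicity $N$. All other fibres are reduced and isomorphic to $E$.

**Lemma 3.2.** *The automorphism $\sigma$ has exactly six fixed points on $Y$. One lies over each $(0,o_i)$, with tangent eigenvalues $(\omega,\omega)$. One lies over each $(\infty,o_i)$, with tangent eigenvalues $(\omega^{-1},\omega)$.*

*Proof.* The six listed points are the fixed points on $\mathbb P^1\times E$, and they have the stated eigenvalues. The map $\psi$ is étale over them.

The fibre over each is a torsor under $A$, acting by $a\cdot[b,x]=[b,x+a]$. We have $\sigma(a\cdot y)=(\omega a)\cdot\sigma(y)$. Since $1-\omega$ has norm $3$, it is invertible on $A$. So each of these fibres contains exactly one fixed point. ∎

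### 3.3. The curve

By Lemma 3.1, Lemma 2.1 applies to $\psi$ and $\Gamma$ with $s=3$ and $r=3(k-1)$. The three singular points of $\psi^*\Gamma$ form a free $\sigma$-orbit. After blowing them up, equation (1) gives a smooth irreducible curve $\widetilde C$ with
$$\widetilde C^{\,2}=N(3N-3-3N)=-3N,\qquad 2g(\widetilde C)-2=6k(k-1).$$

Since $f(o_i)=0$, this curve contains the three fixed points over $z=0$ and misses the three over $z=\infty$. Blow up the former as well. Call the resulting surface $\widehat Y$, and let $\widehat C$ be the strict transform of $\widetilde C$. Then
$$\widehat C^{\,2}=-3N-3 .$$

The automorphism $\sigma$ fixes the last three exceptional curves pointwise, so $\widehat Y/\sigma$ is smooth along their images. The only singularities of $\widehat Y/\sigma$ are three points of type $A_2$ over $z=\infty$.

Define $X_N$ to be the minimal resolution of $\widehat Y/\sigma$, and put $C_N=\widehat C/\sigma$. This is a smooth irreducible curve avoiding the singular points, so we regard it as a curve on $X_N$. As $\widehat C$ is not fixed pointwise, the pull-back of $C_N$ is $\widehat C$. Therefore
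$$C_N^2=\tfrac13\widehat C^{\,2}=-(N+1).$$
The triple cover $\widehat C\to C_N$ has three ramification points. Thus $6k(k-1)=3(2g(C_N)-2)+6$, which gives $g(C_N)=k(k-1)$.

### 3.4. The surface is rational

Let $X'$ be the surface obtained in the same way, but without blowing up the free orbit. Then $X_N$ is the blow-up of $X'$ at one point $p$.

The function $t=z^3$ defines an elliptic fibration $X'\to\mathbb P^1$. Write $\Phi$ for the class of a fibre. The fibres over $t\ne0,1,\infty$ are smooth. The other three are as follows.

**Over $t=1$.** The automorphism $\sigma$ permutes the three multiple fibres of $Y$. So the fibre is $ND$, with $D$ a smooth elliptic curve. It contains $p$.

**Over $t=0$.** The fibre of $Y$ over $z=0$ is an elliptic curve on which $\sigma$ has three fixed points. Its quotient is a smooth rational curve $Z$. The three exceptional curves give disjoint smooth rational curves $\Theta_i$ with $\Theta_i^2=-3$, each meeting $Z$ transversally once. The quotient map is ramified with index $3$ over the $\Theta_i$, and is generically unramified over $Z$. So the fibre is
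$$3Z+\Theta_1+\Theta_2+\Theta_3 .$$
From $\Phi\cdot Z=0$ we get $Z^2=-1$. Contracting $Z$ to a point $q$ gives a fibre of Kodaira type $IV$.

**Over $t=\infty$.** The quotient of the fibre of $Y$ is a smooth rational curve through the three $A_2$ points. Let $Z'$ be its strict transform. The standard resolution of these points gives the fibre
$$3Z'+\sum_{i=1}^3(2\Theta_i'+\Theta_i''),$$
where $Z',\Theta_i',\Theta_i''$ form a chain and $\Theta_i',\Theta_i''$ are $(-2)$-curves. From $\Phi\cdot Z'=0$ we get $Z'^2=-2$. This fibre has type $IV^*$.

Let $V$ be obtained from $X'$ by contracting $Z$. It is a relatively minimal elliptic surface over $\mathbb P^1$ with Euler number $4+8=12$. So $K_V^2=0$ and $\chi(\mathcal O_V)=1$. Kodaira's canonical bundle formula [BHPV, V.12] gives
$$K_V\sim(\chi(\mathcal O_V)-2)\Phi+(N-1)D\sim-D .$$
All plurigenera therefore vanish, and then $h^1(\mathcal O_V)=0$. By Castelnuovo's criterion $V$ is rational. Its Picard number is $10$.

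We have shown that $X_N$ is the blow-up of the rational surface $V$ at two distinct points $p,q$. In particular, $X_N$ has Picard number $12$ for every $N$.

**Remark 3.3 (a check by adjunction).** The function $t$ has degree $3kN$ on $C_N$, and $C_N\cdot\Theta_i=1$. So $C_N$ has intersection number $3k$ with the pull-back of $D$, and $kN-1$ with $Z$. It has intersection number $N$ with the exceptional curve over $p$. Hence
$$K_{X_N}\cdot C_N=-3k+(kN-1)+N=2k^2.$$
This gives $C_N^2+K_{X_N}\cdot C_N=2k(k-1)-2$, in agreement with the genus found above.

## 4. The eleven points can be taken distinct

**Proposition 4.1.** *The surface $V$ is the blow-up of $\mathbb P^2$ at nine distinct points, with no three on a line and no six on a conic.*

*Proof.* **Step 1: a polarization.** We construct an ample class $L$ such that
$$L\cdot\Theta>L\cdot D\quad\text{for every component $\Theta$ of a reducible fibre.} \tag{2}$$

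Start with any ample class. Let $\sum n_j\Theta_j$ be a reducible fibre. By Zariski's lemma [BHPV, III.8.2], the kernel of its intersection matrix is spanned by $(n_j)$. So we can add a rational combination of the $\Theta_j$ to make all the numbers $L\cdot\Theta_j$ equal. Their common value is $N(L\cdot D)/\sum n_j$.

Here $\sum n_j$ is $3$ or $12$, and $N\ge13$. So (2) holds once this is done for both reducible fibres. The resulting class is relatively ample. Add a large multiple of $\Phi$ and clear denominators.

An effective class $\alpha$ with $\alpha\cdot D=0$ is supported on fibres. If also $\alpha^2<0$, it contains a component of a reducible fibre. Thus (2) implies:
$$\text{if }\ \alpha\cdot D=0,\quad \alpha^2=-2,\quad L\cdot\alpha\le L\cdot D,\ \text{ then $\alpha$ is not effective.} \tag{3}$$

**Step 2: a plane model of minimal degree.** Since $-K_V$ is nef, $V$ has no irreducible curve of self-intersection less than $-2$. So $V$ has a birational morphism to $\mathbb P^2$, $\mathbb F_0$ or $\mathbb F_2$, and in the last case no point of the negative section is blown up. The blow-up of a point of $\mathbb F_0$, or of a point of $\mathbb F_2$ off the negative section, maps birationally onto $\mathbb P^2$. Hence birational morphisms $V\to\mathbb P^2$ exist.

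Choose one minimizing $L\cdot\ell$, where $\ell$ is the pull-back of a line. Let $x_1,\dots,x_9$ be its centres, possibly infinitely near. Let $e_1,\dots,e_9$ be the total exceptional divisors, numbered so that
$$L\cdot e_1\ge\dots\ge L\cdot e_9.$$
If $x_j$ is infinitely near $x_i$, then $e_i-e_j$ is effective and nonzero, so $i<j$. The points can therefore be blown up in this order.

Put
$$\alpha_0=\ell-e_1-e_2-e_3,\qquad \alpha_i=e_i-e_{i+1}\quad(1\le i\le8).$$
We claim that $L\cdot\alpha_0\ge0$. This is Noether's classical argument. Suppose $L\cdot\alpha_0<0$. Then $x_1,x_2,x_3$ are not collinear. No exceptional curve or its strict transform is blown up twice, as this would create a curve of self-intersection at most $-3$. So $x_1,x_2,x_3$ are the base points of a quadratic Cremona transformation of one of the three standard types [Do, Chapter 7]. Then $|\ell+\alpha_0|$ defines a birational morphism $V\to\mathbb P^2$, contradicting minimality.

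Thus $L\cdot\alpha_i\ge0$ for $0\le i\le8$.

**Step 3: position of the points.** We have
$$D\sim3\ell-\sum e_i=3\alpha_0+2\alpha_1+4\alpha_2+6\alpha_3+5\alpha_4+4\alpha_5+3\alpha_6+2\alpha_7+\alpha_8 .$$
For $i<j$, it follows that $L\cdot(e_i-e_j)\le L\cdot D$. By (3), $e_i-e_j$ is not effective. So the nine points are distinct points of $\mathbb P^2$.

For a triple $I$ of indices, put $\gamma_I=\ell-\sum_{i\in I}e_i$. Then $L\cdot\gamma_I\ge L\cdot\alpha_0\ge0$. For any partition of the nine indices into triples $I,J,J'$, we have $D\sim\gamma_I+\gamma_J+\gamma_{J'}$. So both $\gamma_I$ and $\gamma_I+\gamma_J$ have $L$-degree at most $L\cdot D$. Both have square $-2$ and are orthogonal to $D$. By (3), neither is effective. Hence no three of the points lie on a line, and no six lie on a conic. ∎

**End of the proof of Theorem A.** It remains to choose the plane model so that $p$ and $q$ lie on no exceptional curve.

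Suppose $V$ is presented as the blow-up of nine distinct points, no three collinear. Suppose one of $p,q$ lies on an exceptional curve, say $e_1$. Let $\ell_{ij}$ be the strict transform of the line $x_ix_j$. For fixed $i$, the curves $\ell_{ij}$ are pairwise disjoint.

At least six indices $i\in\{2,\dots,9\}$ therefore satisfy $p,q\notin\ell_{1i}$. Fix one such $i$. Among the remaining such indices, of which there are at least five, choose $j$ with $p,q\notin\ell_{ij}$.

The quadratic transformation centred at $x_1,x_i,x_j$ gives a new presentation of $V$ as a blow-up of nine distinct points. It replaces the exceptional curves $e_1,e_i,e_j$ by $\ell_{ij},\ell_{1j},\ell_{1i}$ and keeps the other six. So fewer of the points $p,q$ now lie on exceptional curves.

Start from the model of Proposition 4.1. At most two such moves are needed. The second is allowed, because after the first move no three of the new points are collinear. Indeed, written in the original basis, the class of a line through three new points has one of the forms
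$$-\gamma_I,\qquad e_a-e_b,\qquad \gamma_I,\qquad \gamma_I+\gamma_J\quad(I\cap J=\emptyset),$$
and none of these is effective.

Thus $X_N$ is the blow-up of $\mathbb P^2$ at eleven distinct points. There are infinitely many primes $N\equiv1\pmod3$, so $H(\mathbb P^2;11)=-\infty$. For $n>11$, blow up further general points. ∎

## 5. Proof of Corollary B

We use the following operation here and in §6.

**Replacement of an exceptional curve.** Let $S$ be a blow-up of $\mathbb P^2$ at distinct points, and let $e$ be the exceptional curve over one of them, $x$. Blow up two general points $a,b$ and apply the quadratic transformation centred at $x,a,b$. The new surface is again a blow-up of $\mathbb P^2$ at distinct points. Its exceptional curves are the old ones other than $e$, together with the strict transforms of the lines $xa$, $xb$, $ab$.

On $S$, these three curves are general members of the base-point-free systems $|\ell-e|$ and $|\ell|$. We may therefore require that they avoid a given point and meet a given smooth curve transversally. We may also require that $a,b$ avoid a given proper closed subset. If the original points are $\mathbb Q$-rational, we can choose $a,b$ rational, and the new points are then rational too.

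**Proof of (1).** Choose a finite morphism $g:S\to\mathbb P^2$, say of degree $\delta$. Given $N$, compose $g$ with a general automorphism of $\mathbb P^2$. Then $g$ is étale over the eleven points. So $S'=S\times_{\mathbb P^2}X_N$ is the blow-up of $S$ at $11\delta$ distinct points.

Let $g':S'\to X_N$ be the projection. The divisor $g'^*C_N$ is smooth near the exceptional curves, because $g'$ is étale there. It is smooth elsewhere by Kleiman's transversality theorem for a general translate [Kl]. Its components are therefore disjoint, and any component $C'$ satisfies
$$C'^2=C'\cdot g'^*C_N=\deg(C'\to C_N)\,C_N^2\le-(N+1).$$
Take $n=11\delta$.

**Proof of (2).** Replace each of the eleven exceptional curves of $X_N$ in turn. Choose the new points off $C_N$ and the new exceptional curves transversal to $C_N$. We obtain a blow-up of $\mathbb P^2$ at $33$ distinct points containing $C_N$, with unchanged self-intersection.

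Each new exceptional curve meets $C_N$ in at least two points. Indeed, $C_N$ is not rational, so a pencil of lines induces on it a map to $\mathbb P^1$ of degree at least $2$. The plane image of $C_N$ therefore has an ordinary singular point at each of the $33$ points, and is smooth elsewhere.

**Proof of (3).** Let $U$ be the variety of ordered $11$-tuples of distinct points of $\mathbb P^2$, with its universal family of blow-ups.

The ideal sheaf of eleven distinct points is generated by forms of degree $11$. So $12\ell-\sum e_i$ is very ample on every fibre. Put $M=15\ell-\sum e_i$. On every fibre $M$ is very ample, and the classes
$$K+2M=27\ell-\sum e_i,\qquad 4M-K=63\ell-5\sum e_i$$
are ample.

By Kodaira vanishing, the spaces $H^0(4M)$ form a vector bundle over $U$. Let $T$ be the open subset of its total space consisting of the sections $s$ whose zero scheme is a smooth curve. It is smooth and irreducible. The double covers $y^2=s$ form a smooth projective family over $T$. Their canonical classes are the pull-backs of $K+2M$, so they are ample.

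On $X_N$, choose $s$ with zero curve transversal to $C_N$. The preimage of $C_N$ is a smooth double cover with at least one branch point, so it is irreducible. Its self-intersection is $-2(N+1)$. ∎

## 6. Proof of Theorem C

We replace the elliptic curve by the multiplicative group. Put $N=F_m$ and $a=F_{m-1}$. These are coprime. Since $3\nmid m$, the number $N=2k+1$ is odd, and $k\ge1$.

### 6.1. The function

We use a classical Padé construction. A count of $2k+2$ unknowns against $2k+1$ linear conditions gives $P,Q\in\mathbb Q[x]$ of degree at most $k$, not both zero, with
$$x^NP-Q=(x-1)^NR$$
for some polynomial $R$. Since $k<N$, neither $P$ nor $Q$ is zero, and $f=x^NP/Q$ is nonconstant.

The Wronskian
$$W=(x^NP)'Q-x^NPQ'=((x-1)^NR)'Q-(x-1)^NRQ'$$
is nonzero and divisible by $x^{N-1}(x-1)^{N-1}$. Its degree is at most $N+\deg P+\deg Q-1\le2N-2$. Hence $W$ is a constant multiple of $x^{N-1}(x-1)^{N-1}$, and $\deg P=\deg Q=k$.

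The exact orders of $W$ at $0$ and $1$ show that $P(0)Q(0)\ne0$ and $R(1)Q(1)\ne0$. A common zero of $x^NP$ and $Q$ would be a zero of $W$, so there is none.

Thus $f$ has degree $3k+1$. It fixes $0,1,\infty$, with ramification index $N$ at each. By Riemann–Hurwitz it has no other ramification. Precompose $f$ with a general Möbius transformation over $\mathbb Q$. Its three critical points then lie in $\mathbb Q^*$, and
$$f(0),f(\infty)\notin\Sigma:=\{0,1,2,\infty\}.$$

The graph $\Gamma=\{z=f(x)\}\subset\mathbb P^1_z\times\mathbb P^1_x$ avoids $\Sigma\times\{0,\infty\}$, and $\Gamma^2=6k+2=3N-1$.

### 6.2. The cover

Consider the rational map of degree $N$
$$\mathbb P^1_z\times\mathbb P^1_w\dashrightarrow\mathbb P^1_z\times\mathbb P^1_x,\qquad x=w^N\left(\frac{z(z-2)}{z-1}\right)^{a}.$$
It has four indeterminacy points, one over each point of $\Sigma$. Near each of them, $x$ or $x^{-1}$ is a unit times $\nu^N/\xi^a$. Here $\xi$ is a local parameter on the $z$-line and $\nu=w^{\pm1}$.

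The Euclidean algorithm
$$(F_m,F_{m-1})\to(F_{m-1},F_{m-2})\to\dots\to(1,1)$$
shows that each indeterminacy is resolved by $m-1$ blow-ups at $\mathbb Q$-rational points. Let $\psi:Y\to\mathbb P^1\times\mathbb P^1$ be the resulting morphism.

Along the last exceptional curve over a point of $\Sigma$, the functions $\xi$ and $\nu$ vanish to orders $N$ and $a$, and $x$ is a coordinate on that curve. Near the part of it where $x\ne0,\infty$, the function $\xi$ is a unit times the $N$-th power of a local equation. All other components of the same fibre map into $\Sigma\times\{0,\infty\}$.

So, outside $\Sigma\times\{0,\infty\}$, the map $\psi$ is finite and is branched only along the six lines $z\in\Sigma$ and $x\in\{0,\infty\}$. Along these lines it has the local form required in Lemma 2.1.

The curve $\Gamma$ meets the six lines transversally, except at three rational points where the intersection multiplicity is $N$. Each of these three points has a unique preimage, which is therefore rational. After blowing up the preimages, Lemma 2.1 gives a smooth geometrically irreducible curve $C$ over $\mathbb Q$ with
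$$C^2=N(3N-1-3N)=-F_m .$$

The surface containing $C$ is obtained from $\mathbb P^1\times\mathbb P^1$ by $4(m-1)+3$ blow-ups at rational points. Hence it is obtained from $\mathbb P^2$ by $4m$ blow-ups at rational, possibly infinitely near, points.

### 6.3. Distinct points

Perform these $4m$ blow-ups one at a time, keeping at each stage a presentation as a blow-up of $\mathbb P^2$ at distinct rational points.

If the next centre lies on a current exceptional curve, first replace that curve as in §5, with the three new exceptional curves avoiding the centre. Choose the two auxiliary points away from the images of $C$ and of all the original centres. The auxiliary blow-ups then commute with the original ones and do not change $C^2$.

Each step adds at most three points. The final surface is a blow-up of $\mathbb P^2$ at no more than $12m$ distinct rational points. ∎

## 7. What remains open

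For blow-ups of $\mathbb P^2$ at $n$ distinct points, a bound depending only on $n$ exists for $n\le9$ and does not exist for $n\ge11$. We do not know the answer for $n=10$.

The construction in Theorem A uses torsion points of unbounded order: the bundle $\mathcal O_D(D)$ has exact order $N$ [BHPV, III.8.3]. If the nine points of Proposition 4.1 are rational over a number field $K$, then $D$ is an elliptic curve over $K$ with a $K$-rational point of order $N$. By Merel's theorem [Me], $[K:\mathbb Q]$ must then tend to infinity with $N$.

This leaves room for an arithmetic form of uniformity. Is negativity on blow-ups of $\mathbb P^2$ at $n$ points of $\mathbb P^2(K)$ bounded in terms of $n$ and $[K:\mathbb Q]$? By Theorem C, any such bound is at least exponential in $n$, already for $K=\mathbb Q$.

## References

- [BHPV] W. Barth, K. Hulek, C. Peters, A. Van de Ven, *Compact Complex Surfaces*, 2nd ed., Springer, 2004.
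- [BDH] Th. Bauer, S. Di Rocco, B. Harbourne, J. Huizenga, A. Lundman, P. Pokora, T. Szemberg, *Bounded negativity and arrangements of lines*, Int. Math. Res. Not. (2015); arXiv:1407.2966.
- [BHK] Th. Bauer, B. Harbourne, A. L. Knutsen, A. Küronya, S. Müller-Stach, X. Roulleau, T. Szemberg, *Negative curves on algebraic surfaces*, Duke Math. J. 162 (2013), 1877–1894.
- [CD] S. Cantat, I. Dolgachev, *Rational surfaces with a large group of automorphisms*, J. Amer. Math. Soc. 25 (2012); arXiv:1106.0930.
- [CvD] R. Cheng, R. van Dobben de Bruyn, *Unbounded negativity on rational surfaces in positive characteristic*, J. reine angew. Math. 783 (2022).
- [CR] C. Ciliberto, X. Roulleau, *On finiteness of curves with high canonical degree on a surface*, arXiv:1406.7478.
- [DHS] A. Dimca, B. Harbourne, G. Sticlaru, *On the Bounded Negativity Conjecture and singular plane curves*, arXiv:2101.07187.
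- [Do] I. Dolgachev, *Classical Algebraic Geometry: A Modern View*, Cambridge University Press, 2012.
- [Ha] F. Hao, *Weak bounded negativity conjecture*, Proc. Amer. Math. Soc. 147 (2019).
- [Kl] S. Kleiman, *The transversality of a general translate*, Compositio Math. 28 (1974).
- [LP] R. Laface, P. Pokora, *Towards the weighted bounded negativity conjecture for blow-ups of algebraic surfaces*, arXiv:1709.04651.
- [LZ] S. Lando, A. Zvonkin, *Graphs on Surfaces and Their Applications*, Springer, 2004.
- [Me] L. Merel, *Bornes pour la torsion des courbes elliptiques sur les corps de nombres*, Invent. Math. 124 (1996).
- [Mi] Y. Miyaoka, *The orbibundle Miyaoka–Yau–Sakai inequality and an effective Bogomolov–McQuillan theorem*, Publ. Res. Inst. Math. Sci. 44 (2008).
- [PR] P. Pokora, J. Roé, *Harbourne constants, pull-back clusters and ramified morphisms*, arXiv:1810.03926.
- [Ro] X. Roulleau, *Bounded negativity, Miyaoka–Sakai inequality and elliptic curve configurations*, arXiv:1411.6996.
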